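# The coideal ∗-subalgebras of q-deformed compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact connected Lie group and let $q>0$, $q\neq1$. We classify all coideal ∗-subalgebras of $\mathcal O(G_q)$, that is, all embedded quantum homogeneous spaces of $G_q$. Each is the algebra of invariants of a quantum symmetric pair in a Levi subgroup together with a subgroup of the maximal torus. We give an exact parametrization. It follows that every idempotent state on $G_q$ is the Haar state of a quantum subgroup.

## 1. Introduction

A *coideal* will mean a unital ∗-subalgebra $B\subseteq\mathcal O(G_q)$ with $\Delta(B)\subseteq \mathcal O(G_q)\otimes B$. For $q=1$ the coideals are the algebras $\mathcal O(G/H)$ with $H$ a closed subgroup, so classifying them is the quantum form of classifying closed subgroups. The left, right, C\*-algebraic and von Neumann algebraic versions of the problem are equivalent. Coideals also parametrize the intermediate subfactors of a minimal action [To3].

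### Previous results

- **Rank one.** Podleś constructed the quantum spheres [Po], and Tomatsu classified all coideals of $SU_q(2)$ [To1]. De Commer and Yamashita classified all its ergodic actions [DY]. Franz, Skalski and Tomatsu classified the idempotent states on $U_q(2)$, $SU_q(2)$ and $SO_q(3)$ [FST].
- **Special families in higher rank.** Tomatsu characterized the coideals that come from quantum subgroups [To2]. Letzter constructed the quantum symmetric pairs, and characterized them as the maximal coideal subalgebras of $U_q(\mathfrak g)$ specializing to a given $U(\mathfrak g^\theta)$ [Le1, Le2].
- **Enveloping algebras.** Kharchenko [Kh] classified the right coideal subalgebras containing the torus in the quantum Borel algebra of type $B$. Heckenberger and Schneider treated all types [HS]. Heckenberger and Kolb weakened the torus hypothesis for the Borel algebra [HK1], and treated all of $U_q(\mathfrak g)$ under that hypothesis [HK2]. Vocke described generators more generally and worked out $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ [Vo].

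To my knowledge, neither the coideals nor the idempotent states of $G_q$ had been classified for any simple $G$ of rank at least two. We do both for every $G$. No homogeneity or specialization hypothesis is imposed.

### Notation

Let $P$ be the character lattice of a maximal torus, with a Weyl-invariant inner product on $P_{\mathbb R}$ and simple roots $\alpha_i$, $i\in\Pi$. Put
$$\mathbb T=\operatorname{Hom}(P,\mathbb C^\times),\qquad K_\gamma=q^{(\gamma,\cdot)}\in\mathbb T,\qquad K_i=K_{\alpha_i},\qquad q_i=q^{(\alpha_i,\alpha_i)/2}.$$
Let $U$ be the Hopf ∗-algebra generated by $E_i,F_i$ and the group-like elements $t\in\mathbb T$, with the usual relations [Ja] and
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i,\qquad t^*=\bar t.$$

A *module* is a finite-dimensional $U$-module with weights in $P$, equipped with an invariant inner product. The irreducible module $V_\lambda$ has unit highest weight vector $v_\lambda$. The algebra $\mathcal O(G_q)$ is spanned by the matrix coefficients $C_{\xi,v}(u)=\xi(uv)$ of modules.

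We use three subalgebras of $U$:

- $U^{\ge0}$, generated by $\mathbb T$ and all $E_i$;
- $U_X$, generated by $E_k,F_k,K_k^{\pm1}$ for $k\in X\subseteq\Pi$;
- $U(J)$, generated by $U_J$ and $\mathbb T$. This is the algebra $U$ of the Levi subgroup $G_J$.

Let $w_X=s_{k_r}\cdots s_{k_1}$ be a reduced word for the longest element of the Weyl group of $X$. For $i\notin X$ put
$$Z_i=E_{k_r}^{(a_r)}\cdots E_{k_1}^{(a_1)},\qquad a_p=-\langle s_{k_{p-1}}\cdots s_{k_1}\alpha_i,\alpha_{k_p}^\vee\rangle,\qquad m_i=\sum_p a_p .$$
This product of divided powers has weight $w_X\alpha_i-\alpha_i$. It is independent of the reduced word by the quantum Verma identities [Lu, 39.3.7].

### Results

A **datum** $\mathcal D=(J,X,\tau,L,c,s)$ consists of subsets $X\subseteq J\subseteq\Pi$, a permutation $\tau$ of $J$ with $\tau^2=1$, a subgroup $L\subseteq P$, and complex numbers $c_i,s_i$ for $i\in J\setminus X$. Writing $\theta\alpha_i=-w_X\alpha_{\tau i}$, we require:

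- **(D1)** $\tau$ preserves the inner products $(\alpha_i,\alpha_j)$, and $\alpha_{\tau k}=-w_X\alpha_k$ for $k\in X$.
- **(D2)** $\alpha_i-\theta\alpha_i\in L$ and $\alpha_i+\theta\alpha_i\perp L$ for $i\in J$. Moreover $c_i\ne0$, and $s_i=0$ unless $\alpha_i\in L$.
- **(D3)** $\bar c_i\,c_{\tau i}=(-1)^{m_i}q^{-(\alpha_i,\alpha_i+\theta\alpha_i)}$ and $\bar s_i=\bar c_is_i$.
- **(D4)** $c_i=c_{\tau i}$ if $(\alpha_i,\theta\alpha_i)=0$, and $\langle L,\alpha_i^\vee\rangle\subseteq2\mathbb Z$ if $\theta\alpha_i=-\alpha_i$.

Condition (D3) forces $m_i$ to be even when $\tau i=i$. Hence $(X,\tau)$ is a Satake diagram on $J$, that is, an admissible pair in the sense of [Ko]. Put
$$r_i=K_iF_i+c_iZ_{\tau i}E_{\tau i}+s_i(1-K_i)\qquad(i\in J\setminus X).$$
For a $U(J)$-module $V$, define
$$V^{\mathcal D}=\{v\in V:\ v\text{ is }U_X\text{-invariant, all weights of }v\text{ lie in }L,\ r_iv=0\text{ for all }i\in J\setminus X\}.$$
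Let $B_{\mathcal D}$ be the span of the $C_{\xi,v}$ with $V$ a module, $\xi\in V^*$ and $v\in V^{\mathcal D}$.

**Theorem A.** *The map $\mathcal D\mapsto B_{\mathcal D}$ is a bijection from the set of data onto the set of coideals of $\mathcal O(G_q)$. The multiplicity $\dim V_\lambda^{\mathcal D}$ is the number of irreducible $U(J)$-summands of $V_\lambda$ whose highest weight lies in $L$.*

In particular, a coideal that contains no quantum flag algebra $\mathcal O(G_q/G_{J,q})$ with $J\ne\Pi$ is multiplicity free.

**Theorem B.** *Every idempotent state on $\mathcal O(G_q)$ is the Haar state of a quantum subgroup. These states correspond bijectively to the pairs $(J,L)$, where $J\subseteq\Pi$ and $L\subseteq P$ is a subgroup orthogonal to all $\alpha_i$, $i\in J$.*

**Corollary C.** *For every unital right coideal ∗-subalgebra $I\subseteq U$ there is a unique datum $\mathcal D$ such that $V^{\mathcal D}$ is the space of $I$-invariant vectors in every module $V$.*

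For $SU(2)$, with $P=\mathbb Z$ and $\alpha=2$, Theorem A gives Tomatsu's list:

- $J=\emptyset$ gives the quotients by closed subgroups of the torus.
- $J=X=\Pi$ gives $\mathbb C$.
- $J=\Pi$, $X=\emptyset$ gives the nonstandard Podleś spheres ($L=2\mathbb Z$) and the quantum projective planes ($L=4\mathbb Z$, $s=0$).

### Method

We take from [Kh] the idea that a coideal subalgebra of a quantum Borel algebra is controlled by roots. Our use of leading terms and skew derivations resembles the differential calculus there.

The $R$-matrix turns an arbitrary coideal $B$ into a right coideal subalgebra of $U^{\ge0}$. In §3 we examine this algebra one simple root at a time. In §4 we deduce that $B$ either comes from a proper Levi subgroup or is multiplicity free. In the second case a leading-term analysis of skew derivations produces the Satake diagram and the relations $r_i$ (§§5–6).

The shape of the answer was suggested by Karolinsky's classification of Poisson homogeneous spaces [Ka]. The $r_i$ are Letzter's generators in a different normalization, and reality conditions like (D3) appear in [Le2, BW, DNTY]. Surjectivity in Theorem A uses only textbook facts about $U$. Injectivity and the multiplicity formula use one theorem of Letzter, stated in §7.

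## 2. Preliminaries

### Standard facts

The braiding $\sigma:V\otimes W\to W\otimes V$ is the module isomorphism given on weight vectors by
$$\sigma(v\otimes w)=q^{-(\operatorname{wt}v,\operatorname{wt}w)}\,\Theta(w\otimes v).\tag{1}$$
Here $\Theta=\sum_{\beta\ge0}\Theta_\beta$ with $\Theta_\beta\in U^-_{-\beta}\otimes U^+_\beta$, $\Theta_0=1$ and $\Theta_{\alpha_i}=-(q_i-q_i^{-1})F_i\otimes E_i$ [Ja, Ch. 7].

Let $S$ be the antipode. The map $\omega(u)=S(u)^*$ is an antilinear algebra involution, with $\omega(E_i)=-F_i$ and $\omega(K_i)=K_i^{-1}$. For $v\in V$ put $\bar v=\langle v,\cdot\rangle\in V^*$. Then
$$u\bar v=\overline{\omega(u)v}.\tag{2}$$

Let $v$ be $U_X$-invariant and let $i\notin X$. If $E_iv\ne0$, it is a lowest weight vector for $U_X$, and $Z_i$ carries it through extremal vectors to a highest weight vector. Thus
$$E_kZ_iE_iv=0\quad(k\in X),\qquad\qquad Z_iE_iv=0\ \Longrightarrow\ E_iv=0.\tag{3}$$

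Let $Z_i'$ be $Z_i$ with each $E_k$ replaced by $F_k$, so that $\omega(Z_i)=(-1)^{m_i}Z_i'$. Under (D1) we have $(\alpha_{\tau i},\alpha_k)=-(w_X\alpha_i,\alpha_k)$ for $k\in X$. The reversed reduced word therefore gives $Z_{\tau i}=E_{k_1}^{(a_1)}\cdots E_{k_r}^{(a_r)}$. In particular $Z_i$ and $Z_{\tau i}$ have the same weight. Since $F^{(a)}E^{(a)}$ fixes a lowest weight vector of weight $-a$,
$$Z_{\tau i}'Z_iE_iv=E_iv.\tag{4}$$

### Coideals as families of invariants

By the Peter–Weyl decomposition, a coideal $B$ is determined by the subspaces
$$V^H=\{v\in V: C_{\xi,v}\in B\text{ for all }\xi\in V^*\}.$$
The letter $H$ is only a label for this family, and we call the elements of the $V^H$ *invariants*. The families that arise from coideals are exactly those satisfying:

- **(H1)** module maps send invariants to invariants;
- **(H2)** $\mathbb C^H=\mathbb C$ and $V^H\otimes W^H\subseteq(V\otimes W)^H$;
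- **(H3)** $z\in V^H$ implies $\bar z\in(V^*)^H$.

Fix such a family. Let $L(H)\subseteq P$ be generated by all weights occurring in invariants. Let $X(H)$ be the set of $i$ such that $E_i$ and $F_i$ kill all invariants. Then $\alpha_i\perp L(H)$ for $i\in X(H)$.

**Lemma 2.1.** *If, for some $a\in\mathbb C$, either $F_i-a(1-K_i^{-1})$ or $E_i-a(1-K_i)$ kills all invariants, then $i\in X(H)$.*

*Proof.* By (2) and (H3), in either case there is $b\in\mathbb C$ such that every invariant $z$ satisfies
$$F_iz=b(1-K_i^{-1})z,\qquad E_iz=-\bar b(1-K_i)z.$$
Assume $b\neq0$ and $z\ne0$. Write $z=\sum z_n$ with $K_iz_n=q_i^nz_n$. The first equation shows that the largest $n$ with $z_n\ne0$ is $0$, and the second shows that the smallest is $0$. So both right-hand sides vanish. ∎

We next set up the usual module category of a coideal (compare [DY]). An *$H$-map* $V\to W$ is a map $v\mapsto f(z\otimes v)$, where $z\in M^H$ for some module $M$ and $f:M\otimes V\to W$ is a module map. An *$H$-subspace* is the range of an $H$-map.

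**Lemma 2.2.**

1. *$H$-maps include the module maps and preserve invariants. They are closed under linear combinations, composition, adjoints and $\varphi\mapsto\varphi\otimes\mathrm{id}$.*
2. *$H$-subspaces are closed under sums, intersections, orthogonal complements, images under $H$-maps and $Y\mapsto Y\otimes W$. The orthogonal projection $p_Y$ onto an $H$-subspace is an $H$-map.*
3. *If $Y\subseteq V\otimes W$ is an $H$-subspace, so is its support $\sum_{\xi\in W^*}(\mathrm{id}\otimes\xi)Y$. If $\varphi$ is an $H$-map defined on $V\otimes W$, then $\{v:\varphi(v\otimes W)=0\}$ is an $H$-subspace.*
4. *$H$-subspaces are stable under $U_{X(H)}$ and under every $t\in\mathbb T$ that is trivial on $L(H)$.*

*Proof.* For adjoints, note that $\bar z:M\to\mathbb C$ is the $H$-map $x\mapsto\operatorname{ev}(\bar z\otimes x)$, and that the adjoint of $f(z\otimes\cdot)$ is $(\bar z\otimes\mathrm{id})f^*$. The rest of part 1 follows from (H1) and (H2).

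Part 2 follows because the range projection of $\varphi$ is a polynomial in $\varphi\varphi^*$.

In part 3, let ${}^*W$ be the dual module formed with $S^{-1}$. The support of $Y$ is the image of $Y\otimes{}^*W$ under the module map $\mathrm{id}\otimes\operatorname{ev}$. The second space is the orthogonal complement of the support of the range of $\varphi^*$.

The elements in part 4 generate a Hopf subalgebra that acts trivially on invariants. Hence they commute with $H$-maps. ∎

Note that $\mathrm{id}\otimes\varphi$ need not be an $H$-map.

## 3. Passing to the Borel algebra

For $z\in M^H$ and $\xi\in M^*$, define an operator on each module $W$ by
$$\ell_{\xi,z}\,y=(\mathrm{id}\otimes\xi)\,\sigma^{-1}(z\otimes y).$$
By (1), for $y$ of weight $\mu$,
$$\ell_{\xi,z}\,y=\xi(K_\mu z)\,y+\sum_i(q_i-q_i^{-1})\,\xi(K_{\mu+\alpha_i}F_iz)\,E_iy+\cdots,\tag{5}$$
where the omitted terms involve products of at least two $E$'s. By the hexagon identities, the $\ell_{\xi,z}$ span a right coideal subalgebra of $U^{\ge0}$. The next proof shows that any simple root this algebra misses belongs to $X(H)$.

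**Proposition 3.1.** *If $Y\subseteq W$ is an $H$-subspace, so is $U^{\ge0}Y$.*

*Proof.* Let $\Lambda$ be the image of $U^{\ge0}$ in $\operatorname{End}W$. Let $\mathcal R\subseteq\Lambda$ be the subalgebra generated by all $\ell_{\xi,z}$, the $E_k$ with $k\in X(H)$, and the $t\in\mathbb T$ trivial on $L(H)$.

By Lemma 2.2(3), $\sum_\xi\ell_{\xi,z}Y$ is an $H$-subspace. Iterating and using Lemma 2.2(4), we see that $\mathcal RY$ is an $H$-subspace. It suffices to prove $\mathcal R=\Lambda$.

Write $\Lambda=\bigoplus_\mu\mathbb Ce_\mu\oplus\mathfrak r$, where the $e_\mu$ are the weight projections and $\mathfrak r$ is the nilpotent ideal generated by the $E_i$. The nonzero operators $E_ie_\mu$ give a basis of $\mathfrak r/\mathfrak r^2$. For $x\in\Lambda$ write
$$x\equiv\sum a_\mu(x)e_\mu+\sum b_{\mu,i}(x)E_ie_\mu\pmod{\mathfrak r^2}.$$

*Step 1: $\mathcal R+\mathfrak r=\Lambda$.* We must show that the characters $a_\mu$ are distinct on $\mathcal R$. Suppose $\mu\ne\nu$ and that $a_\mu,a_\nu$ agree on every $\ell_{\xi,z}$. By (5), $K_{\mu-\nu}$ fixes all invariants, so it lies in $\mathcal R$. It separates $a_\mu$ from $a_\nu$, because $q^{(\mu-\nu,\mu-\nu)}\neq1$.

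*Step 2: $\mathcal R\cap\mathfrak r$ maps onto $\mathfrak r/\mathfrak r^2$.* By Step 1 its image is a sub-bimodule over $\Lambda/\mathfrak r$, so it is spanned by some of the $E_ie_\mu$. Suppose a nonzero $E_ie_\mu$ is missing. Then $b=b_{\mu,i}$ vanishes on $\mathcal R\cap\mathfrak r$, and in particular on commutators of elements of $\mathcal R$. Put $a=a_{\mu+\alpha_i}-a_\mu$. From
$$b(xy)=a_{\mu+\alpha_i}(x)b(y)+b(x)a_\mu(y)$$
we get $a(x)b(y)=a(y)b(x)$ for $x,y\in\mathcal R$. Since $a\neq0$ on $\mathcal R$, the functional $b$ is a multiple of $a$ there.

By (5), there is therefore a constant $\kappa$ with $F_iz=\kappa(1-K_i^{-1})z$ for all invariants $z$. Lemma 2.1 gives $i\in X(H)$. But then $E_i\in\mathcal R\cap\mathfrak r$ and $b(E_i)=1$, a contradiction.

Since $\mathfrak r$ is nilpotent, Steps 1 and 2 give $\mathcal R=\Lambda$. ∎

## 4. Reduction to the multiplicity-free case

Let $\mathcal P$ be the class of $U^{\ge0}$-stable $H$-subspaces of modules. Put
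$$J(H)=\{i\in\Pi: F_iN\subseteq N\text{ for all }N\in\mathcal P\}.$$

**Proposition 4.1.** *Let $J=J(H)$. Every $U(J)$-linear map between modules is an $H$-map.*

*Proof.* Let $\mu$ be dominant and orthogonal to all $\alpha_i$, $i\in J$. Put $W=V_\mu$. We first show that $\mathbb Cv_\mu$ is an $H$-subspace.

Let $N\subseteq V$ belong to $\mathcal P$. By (1), $\sigma(N\otimes W)=W\otimes N$. So $W\otimes N$ is an $H$-subspace, and $\mathrm{id}\otimes p_N$ is an $H$-map. Applying Lemma 2.2(3) to $(p_{N^\perp}\otimes\mathrm{id})\,\sigma\,(\mathrm{id}\otimes p_N)$ shows that
$$W^N=\{y\in W:\sigma(y\otimes N)\subseteq N\otimes W\}$$
is an $H$-subspace. It is $U^{\ge0}$-stable, since $uy\otimes n=\sum u_{(1)}(y\otimes S(u_{(2)})n)$.

By (1), $v_\mu\in W^N$. If $(\mu,\alpha_i)\ne0$, then (1) also shows that $F_iv_\mu\in W^N$ if and only if $F_iN\subseteq N$. Such an $i$ is not in $J$. Hence $\bigcap_NW^N$ is a $U^{\ge0}$-stable $H$-subspace that contains $v_\mu$ and no nonzero $F_iv_\mu$. Any nonzero weight vector of weight below $\mu$ can be raised by the $E$'s to a nonzero multiple of some $F_iv_\mu$. So the intersection is $\mathbb Cv_\mu$.

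Applying $p_{\mathbb Cv_\mu}\otimes\mathrm{id}$ to the coevaluation vector now gives
$$v_\mu\otimes\bar v_\mu\in(V_\mu\otimes V_\mu^*)^H.$$
The module $V_\mu\otimes V_\mu^*$ is generated by this weight-zero vector, with defining relations that it is killed by $E_i^{n_i+1}$ and $F_i^{n_i+1}$, where $n_i=\langle\mu,\alpha_i^\vee\rangle$ [Lu, §23.3]. Take $n_i$ large for all $i\notin J$. Then any given $U(J)$-invariant vector in a module is the image of $v_\mu\otimes\bar v_\mu$ under a module map, so it is an invariant. (This is the generation of quantum flag algebras by Plücker coordinates; compare [St].)

Finally, if $g:V\to V'$ is $U(J)$-linear, then $x=(g\otimes\mathrm{id})\operatorname{coev}(1)$ is $U(J)$-invariant and $g=(\mathrm{id}\otimes\operatorname{ev})(x\otimes\cdot)$. ∎

**Corollary 4.2.** *At least one of the following holds.*

1. *For some $J\ne\Pi$ there is a family $H'$ for $G_J$, satisfying (H1)–(H3), with $V^H=V^{H'}$ for all $U$-modules $V$.*
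2. *For every $\lambda$, every nonzero $z\in V_\lambda^H$ has nonzero $v_\lambda$-component.*

*Proof.* Suppose $J=J(H)\neq\Pi$. For a $U(J)$-module $M$ put $M^{H'}=\sum g(V^H)$, summing over all $U$-modules $V$ and all $U(J)$-linear maps $g:V\to M$. This family inherits (H1) and (H2). It inherits (H3) because $\overline{gz}$ is the image of $\bar z$ under the transpose of $g^*$. By Proposition 4.1 it agrees with $H$ on $U$-modules.

Suppose $J(H)=\Pi$, and let $0\ne z\in V_\lambda^H$. The line $\mathbb Cz$ is an $H$-subspace, so $U^{\ge0}z\in\mathcal P$ by Proposition 3.1. It is therefore a submodule, and equals $V_\lambda$. Thus $z$ has a nonzero lowest weight component. Applying this to $\bar z\in V_\lambda^*$ gives the second alternative. ∎

## 5. Skew derivations and the Satake diagram

In this section assume the second alternative of Corollary 4.2. Write $X=X(H)$ and $L=L(H)$. Let $\Gamma=\{\lambda:V_\lambda^H\neq0\}$. For $\lambda\in\Gamma$, the space $V_\lambda^H$ is spanned by a unique vector $z_\lambda=v_\lambda+(\text{lower terms})$.

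Let $\iota_{\lambda,\mu}:V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ be the module map with $v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu$. By (H1) and (H2), $\Gamma$ is a monoid and
$$z_\lambda\otimes z_\mu=\iota_{\lambda,\mu}z_{\lambda+\mu}+\sum_{\nu\in\Gamma,\ \nu<\lambda+\mu}f_\nu(z_\nu)\tag{6}$$
for suitable module maps $f_\nu$.

For $t\in\mathbb T$, a *$t$-derivation* is a family of linear maps $D:V^H\to V$ that commutes with module maps and satisfies
$$D(z\otimes z')=Dz\otimes tz'+z\otimes Dz'.\tag{7}$$
This notion depends only on $t|_L$, and $D$ is determined by the vectors $Dz_\lambda$.

The element $t-1$ defines a $t$-derivation. The elements $F_i$ and $K_i^{-1}E_i$ define $K_i^{-1}$-derivations. So does $K_i^{-1}Z_iE_i$ for $i\notin X$, because $z$ and $K_i^{-1}z'$ are $U_X$-invariant.

The *$\beta$-term* of $D$ is the family $(d_\lambda)_{\lambda\in\Gamma}$, where $d_\lambda$ is the component of $Dz_\lambda$ of weight $\lambda-\beta$.

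**Lemma 5.1.** *Let $D\neq0$ be a $t$-derivation, and let $(d_\lambda)$ be a nonzero $\beta$-term with $\beta$ of minimal height.*

1. *If $\beta=0$, then $d_\lambda=a(\lambda)v_\lambda$, where $a(\lambda)(t(\mu)-1)=a(\mu)(t(\lambda)-1)$ for all $\lambda,\mu\in\Gamma$.*
2. *If $\beta\ne0$, then $t=K_{-\beta}$ on $\Gamma$, this character is nontrivial on $\Gamma$, and for all $\lambda,\mu\in\Gamma$,*
$$(\Theta-1)(v_\mu\otimes d_\lambda)=\big(q^{-(\lambda,\beta)}-q^{(\lambda,\beta)}\big)\,d_\mu\otimes v_\lambda.\tag{8}$$

*Proof.* Apply $D$ to (6) and take the component of weight $\lambda+\mu-\beta$. By minimality of the height, the terms with $\nu<\lambda+\mu$ do not contribute. For the same reason, only the top components of the undifferentiated factors in (7) contribute. Thus
$$\iota_{\lambda,\mu}d_{\lambda+\mu}=t(\mu)\,d_\lambda\otimes v_\mu+v_\lambda\otimes d_\mu.\tag{9}$$
For $\beta=0$ this reads $a(\lambda+\mu)=t(\mu)a(\lambda)+a(\mu)$. Symmetry in $\lambda$ and $\mu$ gives part 1.

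Let $\beta\ne0$. We have $\sigma\iota_{\lambda,\mu}=q^{-(\lambda,\mu)}\iota_{\mu,\lambda}$. Apply $\sigma$ to (9), and compare with (9) for the pair $(\mu,\lambda)$:
$$t(\mu)q^{(\beta,\mu)}\,\Theta(v_\mu\otimes d_\lambda)+q^{(\lambda,\beta)}d_\mu\otimes v_\lambda=t(\lambda)\,d_\mu\otimes v_\lambda+v_\mu\otimes d_\lambda.$$
Choose $\lambda$ with $d_\lambda\neq0$ and take the component in $v_\mu\otimes V_\lambda$. This gives $t(\mu)=q^{-(\beta,\mu)}$ for all $\mu\in\Gamma$. Substituting back gives (8) for all $\lambda,\mu$.

If $d_\lambda\ne0$, then $|\lambda-\beta|\le|\lambda|$. Hence $(\lambda,\beta)>0$ and $t(\lambda)\neq1$. ∎

**Corollary 5.2.** *We have $L=\mathbb Z\Gamma$. For each $i\notin X$ there is $\mu\in\Gamma$ with $(\mu,\alpha_i)>0$.*

*Proof.* By Lemma 5.1(2), if $t$ is trivial on $\Gamma$, then any $t$-derivation with zero $0$-term vanishes. Applied to $t-1$, this shows that $t$ is trivial on $L$. So the subgroups $\mathbb Z\Gamma\subseteq L$ have the same annihilator in $\mathbb T$, and they are equal.

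If $\alpha_i\perp\Gamma$, the same observation shows that $F_i$ kills all invariants. Then $i\in X$ by Lemma 2.1. ∎

**Lemma 5.3.** *Let $t$ be nontrivial on $L$, and let $D$ be a $t$-derivation with $E_kD=0$ for all $k\in X$. Then $D$ is a linear combination of $t-1$ and those $F_i$, $i\notin X$, for which $K_i^{-1}=t$ on $L$.*

*Proof.* The listed derivations satisfy the hypotheses on $D$, so we may subtract them. By Lemma 5.1(1), subtracting a multiple of $t-1$ removes the $0$-term.

Suppose the $\alpha_i$-term $(d_\lambda)$ is now nonzero. Then $t=K_i^{-1}$ on $L$, so $i\notin X$. Fix $\lambda$ with $d_\lambda\ne0$. Equation (8) gives $d_\mu=aF_iv_\mu$ for all $\mu\in\Gamma$, with $a$ independent of $\mu$. Subtracting $aF_i$ removes this term and changes no other term of height at most one.

We may thus assume that all terms of height at most one vanish. Suppose $D\ne0$, and take a nonzero $\beta$-term of minimal height. As $\beta$ has height at least two, the component of (8) whose first factor has weight $\mu-\alpha_i$ gives
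$$F_iv_\mu\otimes E_id_\lambda=0.$$
By Corollary 5.2, $E_id_\lambda=0$ for $i\notin X$. The same holds for $i\in X$ by hypothesis. A vector of weight $\lambda-\beta\neq\lambda$ in $V_\lambda$ that is killed by all $E_i$ is zero. So every $d_\lambda$ vanishes, a contradiction. ∎

**Proposition 5.4.** *There are $\tau,c,s$ such that $\mathcal D=(\Pi,X,\tau,L,c,s)$ satisfies (D1) and (D2), and $V^H\subseteq V^{\mathcal D}$ for all $V$.*

*Proof.* Let $\pi$ be the orthogonal projection of $P_{\mathbb R}$ onto $\mathbb RL$, and put $\theta=1-2\pi$. This involution fixes $\alpha_k$ for $k\in X$, so it commutes with $w_X$.

Fix $j\notin X$. By (3) and Corollary 5.2, Lemma 5.3 applies to $K_j^{-1}Z_jE_j$. So there are constants such that all invariants $z$ satisfy
$$K_j^{-1}Z_jE_jz=\sum_{i\notin X,\ \pi\alpha_i=\pi\alpha_j}a_iF_iz+b(K_j^{-1}-1)z.\tag{10}$$
The weights of $z$ lie in $L$. Projecting (10) onto the weights in $w_X\alpha_j+L$, we may assume that $a_i=0$ unless $\alpha_i+w_X\alpha_j\in L$, and that $b=0$ unless $w_X\alpha_j\in L$. If $w_X\alpha_j\in L$, it is fixed by $w_X$, so $Z_j=1$.

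If all $a_i$ were zero, (3) and Lemma 2.1 would give $j\in X$. So some $a_i\ne0$. For such an $i$,
$$\alpha_i+w_X\alpha_j=\pi(\alpha_i+w_X\alpha_j)=2\pi w_X\alpha_j,$$
that is, $\alpha_i=-\theta w_X\alpha_j$. In particular $i$ is unique.

Thus the isometric involution $-\theta w_X$ permutes the simple roots outside $X$. It also permutes those in $X$, where it equals $-w_X$. Let $\tau$ be the resulting permutation of $\Pi$. Then (D1) holds and $\theta\alpha_i=-w_X\alpha_{\tau i}$. We have just seen that $\alpha_i-\theta\alpha_i\in L$, and $\alpha_i+\theta\alpha_i\perp L$ by the definition of $\theta$.

Finally, multiply (10) by $K_i$, where $i=\tau j$. The element $K_iK_j^{-1}$ is trivial on $L$ and constant on $w_X\alpha_j+L$. So we obtain $r_iz=0$, with $c_i\ne0$ and with $s_i=0$ unless $\alpha_i\in L$. ∎

## 6. Every coideal comes from a datum, and conversely

Conditions (D1) and (D2) have two immediate consequences. First, $K_i=K_{\tau i}$ on $L$. Second, $\alpha_i\in L$ implies $\theta\alpha_i=-\alpha_i$, which in turn implies $\tau i=i$ and $Z_i=1$.

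**Lemma 6.1.** *Let $\mathcal D$ satisfy (D1) and (D2).*

1. *The family $V^{\mathcal D}$ satisfies (H1) and (H2).*
2. *In an irreducible $U(J)$-module, a nonzero $U_X$-invariant vector killed by all $r_i$ has a nonzero highest weight component.*
3. *For $v\in V^{\mathcal D}$,*
$$\omega(r_i)v=\Big((-1)^{m_i}\bar c_ic_{\tau i}\,q^{(\alpha_i,\alpha_i+\theta\alpha_i)}-1\Big)K_i^{-1}E_iv+(\bar s_i-\bar c_is_i)(1-K_i^{-1})v.\tag{11}$$

*Proof.* Write $j=\tau i$.

For part 1, each of the three summands of $K_i^{-1}r_i$ satisfies (7), with $t=K_i^{-1}$, on $U_X$-invariant vectors with weights in $L$.

For part 2, let $x$ be a nonzero weight component of the vector, of weight $\nu$ of maximal height. It is $U_X$-invariant. The component of weight $\nu+w_X\alpha_j$ in the equation for $r_i$ gives $Z_jE_jx=0$. By (3), $E_jx=0$. This holds for all $j\in J\setminus X$, so $x$ is a highest weight vector.

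For part 3, we have
$$\omega(r_i)=-K_i^{-1}E_i-(-1)^{m_i}\bar c_iZ_j'F_j+\bar s_i(1-K_i^{-1}).$$
The equation $r_jv=0$, together with $K_jv=K_iv$, gives
$$F_jv=-c_j\,q^{(\alpha_i,\theta\alpha_i)}Z_iE_iK_i^{-1}v+s_j(1-K_i^{-1})v.$$
Apply $Z_j'$ and use (4). Since $s_i=s_j=0$ unless $i=j$ and $Z_j=1$, we get
$$Z_j'F_jv=-c_j\,q^{(\alpha_i,\alpha_i+\theta\alpha_i)}K_i^{-1}E_iv+s_i(1-K_i^{-1})v.$$
Substitution gives (11). ∎

If $\mathcal D$ is a datum, the right side of (11) vanishes by (D3). By (2), the family $V^{\mathcal D}$ then satisfies (H3). Hence **$B_{\mathcal D}$ is a coideal**.

**Proposition 6.2.** *Every family satisfying (H1)–(H3) equals $V^{\mathcal D}$ for some datum $\mathcal D$.*

*Proof.* We use induction on $|\Pi|$. In the first alternative of Corollary 4.2, apply the inductive hypothesis to $H'$; a datum for $G_J$ is also a datum for $G$. In the second alternative, let $\mathcal D$ be given by Proposition 5.4. We show that $V^H=V^{\mathcal D}$ and verify (D3) and (D4).

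*Equality.* It suffices to treat $V=V_\lambda$. By Lemma 6.1(2), $\dim V_\lambda^{\mathcal D}\le1$. Suppose $0\ne v\in V_\lambda^{\mathcal D}$. Then $\lambda\in L=\mathbb Z\Gamma$, so there is $\mu\in\Gamma$ with $\lambda+\mu\in\Gamma$.

The vector $\iota_{\mu,\lambda}^*(z_\mu\otimes v)$ lies in $V_{\lambda+\mu}^{\mathcal D}=\mathbb Cz_{\lambda+\mu}$, and its top component is nonzero. Therefore $\langle z_\mu\otimes v,\iota_{\mu,\lambda}z_{\lambda+\mu}\rangle\ne0$. It follows that
$$(\bar z_\mu\otimes\mathrm{id})\,\iota_{\mu,\lambda}z_{\lambda+\mu}$$
is nonzero. By Lemma 2.2(1) it lies in $V_\lambda^H$. So $V_\lambda^H=V_\lambda^{\mathcal D}$.

*Condition (D3).* By (H3), $\omega(r_i)$ kills all invariants. Since $i\notin X$, Lemma 2.1 shows that the first coefficient in (11) is zero. The second is then zero because $\alpha_i\not\perp L$.

*First part of (D4).* Suppose $j=\tau i\ne i$ and $(\alpha_i,\theta\alpha_i)=0$. Let $\delta=w_X\alpha_i-\alpha_i=w_X\alpha_j-\alpha_j$. Then $(\alpha_i,\alpha_j)+(\alpha_i,\delta)=0$. Here $(\alpha_i,\alpha_j)\le0$ and $(\alpha_i,\delta)=-|\delta|^2/2$. Hence $\alpha_i\perp\alpha_j$ and $Z_i=Z_j=1$. For every invariant $z$,
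$$0=[F_i+c_iK_i^{-1}E_j,\ F_j+c_jK_j^{-1}E_i]\,z=\frac{c_i-c_j}{q_i-q_i^{-1}}\,(1-K_i^{-2})z.$$
As $\alpha_i\not\perp L$, we get $c_i=c_j$.

*Second part of (D4).* Suppose $\theta\alpha_i=-\alpha_i$. Then $r_i\in U_{\{i\}}$, and (D3) gives $\omega(r_i)=-\bar c_iK_i^{-1}r_i$.

Consider the irreducible $U_{\{i\}}$-module with basis $x_p=F_i^{(p)}x_0$, $0\le p\le n$. The antilinear map $\vartheta(x_p)=(-1)^px_{n-p}$ satisfies $\vartheta u=\omega(u)\vartheta$ and $\vartheta^2=(-1)^n$. It preserves $\ker r_i$, which has dimension at most one by the argument of Lemma 6.1(2). An antilinear map with square $-1$ preserves no line. So $\ker r_i=0$ for odd $n$, and therefore $\langle L,\alpha_i^\vee\rangle\subseteq2\mathbb Z$. ∎

## 7. Multiplicities and uniqueness

We use the existence part of Letzter's quantum Cartan–Helgason theorem.

**Theorem** ([Le2, Theorem 3.4]). *Let $(X,\tau)$ be a Satake diagram of a semisimple Lie algebra. Work over the algebraic closure of $\mathbb C(q)$, with $q$ an indeterminate. Assume:*

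- *$c_i\neq0$, and $c_i=c_{\tau i}$ whenever $(\alpha_i,\theta\alpha_i)=0$;*
- *$s_i=0$ unless $\theta\alpha_i=-\alpha_i$ and $\langle\alpha_i,\alpha_j^\vee\rangle$ is even for all $j$ with $\theta\alpha_j=-\alpha_j$.*

*If $\lambda$ is a spherical weight of the classical symmetric pair, then $V_\lambda$ contains a nonzero $U_X$-invariant vector killed by all $r_i$.*

To compare conventions, consider vectors invariant under $U_X$ and all $K_iK_{\tau i}^{-1}$. On these, Letzter's element $B_i-\varepsilon(B_i)$ from [Le2, (2.1)–(2.4)] acts as $r_i$, with $c_i$ a nonzero multiple of her parameter $d_i$. Her theorem allows all rescalings of the Chevalley generators, and these yield all the parameters listed above.

Classically, the spherical weights are the dominant integral $\lambda$ such that $\theta\lambda=-\lambda$ and $\langle\lambda,\alpha_i^\vee\rangle$ is even whenever $\theta\alpha_i=-\alpha_i$ [Su].

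**Lemma 7.1.** *Let $\mathcal D$ be a datum, and let $M$ be the irreducible $U(J)$-module of highest weight $\lambda$. Then $\dim M^{\mathcal D}$ is $1$ if $\lambda\in L$, and $0$ otherwise.*

*Proof.* By Lemma 6.1(2), only existence for $\lambda\in L$ needs proof. By (D2) and (D4), the restriction of $\lambda$ to the semisimple part of $G_J$ is spherical. The same conditions imply Letzter's hypotheses on $c$ and $s$, because $s_i\ne0$ implies $\alpha_i\in L$.

Apply her theorem to each $\tau$-orbit of connected components of $J$, with the constants $c_i,s_i$ as parameters. On each orbit we may normalize the inner product as usual by changing $q$. In an integral form of the module, the required equations form a homogeneous linear system whose coefficients are regular at our value of $q$. Rank cannot increase under specialization. So there is a nonzero $U_X$-invariant $v\in M$ killed by all $r_i$.

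By (D2), these equations are homogeneous for the grading by $P/L$. Every nonzero homogeneous component of $v$ is thus a solution, and it involves the weight $\lambda$ by Lemma 6.1(2). Hence all weights of $v$ lie in $\lambda+L=L$. ∎

*End of the proof of Theorem A.* Section 6 shows that the map is well defined and surjective, and Lemma 7.1 gives the multiplicity formula. It remains to recover $\mathcal D$ from the family $V^H=V^{\mathcal D}$.

*The set $J$.* A weight vector killed by $r_i$ is killed by $F_i$. So for dominant $\mu$, the vector $v_\mu\otimes\bar v_\mu$ is an invariant if and only if $\mu\perp\alpha_i$ for all $i\in J$. This determines $J$.

*The group $L$.* Let $2\rho_J$ be the sum of the positive roots of $J$. The element $\eta=(1-\theta)2\rho_J$ lies in $L$, and
$$(\eta,\alpha_i)=(2\rho_J,\alpha_i+w_X\alpha_i)>0\qquad(i\in J\setminus X).$$
Since $L\perp\alpha_k$ for $k\in X$, it follows that $L$ is generated by its $J$-dominant elements. For each such $\lambda$, the module $M$ of Lemma 7.1 occurs in the irreducible $U$-module with extremal weight $\lambda$. So $\lambda$ occurs as a weight of an invariant, and $L=L(H)$.

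*The diagram.* We now have $X=\{i\in J:\alpha_i\perp L\}$. By (D2), $\theta=1-2\pi$ on the roots of $J$, where $\pi$ is the orthogonal projection onto $\mathbb RL$. This determines $\tau$.

*The parameters.* If $(c',s')$ gives the same family, then
$$(c_i-c_i')Z_{\tau i}E_{\tau i}+(s_i-s_i')(1-K_i)$$
kills all invariants. If $c_i\ne c_i'$, then (3) and Lemma 2.1 give $\alpha_{\tau i}\perp L$, which is false. So $c_i=c_i'$, and then $s_i=s_i'$. ∎

## 8. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $\phi$ be an idempotent state. For a module $V$, let $\mathbb U_V\in\operatorname{End}V\otimes\mathcal O(G_q)$ be the corresponding unitary corepresentation. The operator $p_V=(\mathrm{id}\otimes\phi)\mathbb U_V$ is an idempotent contraction, hence an orthogonal projection. Put $V^H=p_VV$.

This family satisfies (H1). If $\Omega$ is the cyclic vector of the GNS representation of $\phi$, then $v\in V^H$ if and only if $\mathbb U_V(v\otimes\Omega)=v\otimes\Omega$. This gives (H2). Since $\phi$ is Hermitian, $p_{V^*}\bar v=\overline{p_Vv}$, which gives (H3). So $V^H=V^{\mathcal D}$ for a datum $\mathcal D$.

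Idempotent states are invariant under the antipode [FST, §3]. As $S^2$ is conjugation by $K_{-2\rho}$, where $2\rho$ is the sum of the positive roots, $p_V$ commutes with $K_{2\rho}$. Thus $V^H$ is spanned by eigenvectors of $K_{2\rho}$.

The three summands of $r_i$ change the eigenvalue by three different factors. So for $i\in J\setminus X$, the element $F_i$ would kill all invariants. Lemma 2.1 would then give $\alpha_i\perp L$, contrary to §7. Hence $J=X$.

A datum with $J=X$ is just a pair $(J,L)$ as in the theorem. In that case $V^{\mathcal D}$ is the space of invariants of the Hopf ∗-subalgebra generated by $U_J$ and $\{t\in\mathbb T:t|_L=1\}$. Restricting matrix coefficients to this subalgebra defines a quantum subgroup of $G_q$. Its Haar state acts on each $V$ as the orthogonal projection onto $V^{\mathcal D}$, so it equals $\phi$.

Conversely, every pair $(J,L)$ gives an idempotent state in this way. Distinct pairs give distinct states by Theorem A. ∎

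*Proof of Corollary C.* The $I$-invariant vectors satisfy (H1). They satisfy (H2) because $\Delta(I)\subseteq I\otimes U$.

If $v$ is $I$-invariant, then $\bar v:V\to\mathbb C$ is $I$-linear, since $I^*=I$. Hence $\bar v\otimes\mathrm{id}:V\otimes V^*\to V^*$ is $I$-linear. It sends the coevaluation vector to $\bar v$, which proves (H3). Now apply Theorem A. ∎
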